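\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\dd}{\mathrm d}
\newcommand{\bj}{\mathbf j}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{\bf Entanglement Content of Virtual Particles:\\ the Universal Approach to Saturation in Massive\\ Quantum Field Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the vacuum entanglement of an interval of length $\ell$ in a massive two-dimensional quantum field theory. Its distance from saturation is the mutual information $I(\ell)$ of the two complementary half-lines. Cardy, Castro-Alvaredo and Doyon predicted, by replica methods, that $I(\ell)=\frac18\sum_aK_0(2m_a\ell)+O(e^{-3m\ell})$ independently of the interaction, where $m_a$ are the particle masses and $m$ is the smallest. We prove this law, with remainder $O(e^{-\kappa m\ell})$ for every $\kappa<3\sqrt3/2$, in every theory that satisfies modular nuclearity and has a discrete mass spectrum below $2m$. Integrability is not assumed, and the hypotheses are known to hold in interacting models such as sinh-Gordon. We also show that the predicted remainder is false: already for the free boson it is at least of order $\ell^{-2}e^{-2\sqrt2m\ell}$. The proof uses no replicas. It rests on a non-perturbative second-order expansion of the relative entropy.
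\end{abstract}

\tableofcontents

\section{Introduction}

At large distances, entanglement in massive quantum field theory (QFT) is expected to depend on which particles exist, and not on how they interact. For real particles this is expressed by the qubit formulae for excited states \cite{qubit}. These were derived for the free boson in any dimension in \cite{graphs}, which ends by asking whether general arguments can reach interacting theories, integrable or not.

For virtual particles the same question is older. The vacuum entanglement entropy $S(\ell)$ of an interval saturates at large length, and the prediction is
\begin{equation}\label{conj}
S(\infty)-S(\ell)=\frac18\sum_aK_0(2m_a\ell)+O(e^{-3m\ell}).
\end{equation}
Here $K_0$ is the modified Bessel function, the sum runs over particle species, and $m$ is the lightest mass. This was obtained for integrable models from form factors of branch-point twist fields \cite{CCD,CD}, and proposed for all massive two-dimensional theories in \cite{Doyon}. The leading term agrees with free-field calculations \cite{CH}. The derivations assume analytic properties of twist-field form factors, truncate a form factor series, and continue the result in the number of replicas. To our knowledge \eqref{conj} has not been proved in any interacting model.

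The left-hand side has a cutoff-independent meaning. In a regularised theory the interval has the same entropy as its complement, which consists of two half-lines. Thus $S(\ell)=S_{\rm left}+S_{\rm right}-I(\ell)$, and $S(\infty)-S(\ell)$ is the mutual information $I(\ell)$ of the half-lines. This is defined directly in the continuum as a relative entropy, and it is the quantity we study. The closest rigorous results are bounds. Hollands and Sanders obtained exponential upper bounds on the relative entanglement entropy in integrable models \cite{HS}. Panebianco and Wegener proved finiteness of the mutual information under modular $p$-nuclearity, $p<1$, and applied it to the same models \cite{PW}. The large-distance asymptotics of mutual information is listed as an open problem in \cite{Xu}.

This paper has two aims. The first is a general theorem saying when the relative entropy of two nearby states of a von Neumann algebra is given by its quadratic approximation, the Bogoliubov--Kubo--Mori metric. A Taylor expansion is not available in QFT, because the vacuum is not a bounded perturbation of the product of its marginals.

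The second is to prove the universal law. Under two standard assumptions, discreteness of the mass spectrum below $2m$ and modular nuclearity, we show that
\begin{equation}\label{mainintro}
I(\ell)=\frac18\sum_aK_0(2m_a\ell)+O(e^{-\kappa m\ell})\qquad\text{for every }\kappa<\frac{3\sqrt3}{2}=2.598\ldots
\end{equation}
For the free boson we also show that the remainder is at least a constant times $\ell^{-2}e^{-2\sqrt2m\ell}$. The universal terms in \eqref{conj} are therefore correct, but the exponent $3$ is not.

The mechanism is as follows. The correlations between the half-lines are encoded in the operator $e^{-\ell H}$, and the metric is determined by the boosts. On one-particle states both are fixed by the mass, which leaves no room for the S-matrix. The work lies in controlling multi-particle exchange and the non-quadratic terms. That modular flow determines long-distance mutual information is an idea familiar from replica calculations in conformal field theory \cite{AF,CTT}.

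Section \ref{secrel} contains the theorem on relative entropy, and section \ref{secqft} the proof of \eqref{mainintro}. Section \ref{secconc} discusses what remains open. The free boson is treated in appendix \ref{appfree}.

\section{Relative entropy to second order}\label{secrel}

\subsection{Definitions and main statement}

\subsubsection{Relative entropy}

Let $\cN$ be a von Neumann algebra. All functionals in this section are normal, and $\|g\|$ is the usual norm of a functional. The hermitian part of $g$ is $(g+g^*)/2$, where $g^*(x)=\overline{g(x^*)}$.

We write $S(\omega\|\rho)$ for Araki's relative entropy of positive functionals, and use the following facts \cite[Ch.~5]{OP}. It is jointly convex and lower semicontinuous, and decreases under restriction to subalgebras. If $\omega\le\Lambda\rho$ then $S(\omega\|\rho)\le\omega(1)\log\Lambda$. For $\sigma=(\sigma_++\sigma_-)/2$, Donald's identity reads
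\begin{equation}\label{donald}
S(\sigma_+\|\rho)+S(\sigma_-\|\rho)-2S(\sigma\|\rho)=S(\sigma_+\|\sigma)+S(\sigma_-\|\sigma).
\end{equation}
For a state $\omega$ on a tensor product with marginals $\omega_1,\omega_2$, and states $\rho_1,\rho_2$,
\begin{equation}\label{chain}
S(\omega\|\rho_1\otimes\rho_2)=S(\omega\|\omega_1\otimes\omega_2)+S(\omega_1\|\rho_1)+S(\omega_2\|\rho_2).
\end{equation}

\subsubsection{The Kubo--Mori norm}

For a faithful positive functional $\sigma$, a functional $g$ and $0<u<1$, set
\begin{gather*}
Q^u_\sigma(x,y)=u\,\sigma(x^*y)+(1-u)\,\sigma(yx^*),\qquad
q^u_\sigma(g)=\sup_{x\in\cN}\big[2\re g(x)-Q^u_\sigma(x,x)\big],\\
\|g\|_\sigma^2=\int_0^1q^u_\sigma(g)\,\dd u .
\end{gather*}
Thus $q^u_\sigma$ is the squared norm dual to $Q_\sigma^u$. On the functionals for which it is finite, $\|\cdot\|_\sigma$ comes from a real inner product $\bra\cdot,\cdot\ket_\sigma$. Since $q^u_\sigma(g^*)=q^{1-u}_\sigma(g)$, taking hermitian parts does not increase it.

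If $\sigma'\ge c\sigma$ then $q^u_{\sigma'}\le q^u_\sigma/c$. Consequently,
\begin{equation}\label{compare}
\pm(\sigma'-\sigma)\le b\sigma,\quad b\le\tfrac12
\quad\Longrightarrow\quad
\big|\bra g,g'\ket_{\sigma'}-\bra g,g'\ket_\sigma\big|\le2b\,\|g\|_\sigma\|g'\|_\sigma .
\end{equation}

\subsubsection{Theorem}

The perturbation is split into three parts, which are small in the sense of $L^3$, $L^2$ and $L^1$ respectively.

\begin{theorem}\label{threl}
Let $\varphi,\rho$ be faithful states and $\omega$ a state, with $\rho\ge(1-\varepsilon)\varphi$ and $\omega\le\Lambda\rho$, where $0<\varepsilon\le1/2$. Suppose that
\[
\omega-\varphi=\delta_3+\delta_2+\delta_1
\]
with hermitian terms and $\|\delta_2\|_\varphi\le1$. Suppose also that $\delta_3=\sum_id_i$, a countable sum converging in $\|\cdot\|_\varphi$, where the $d_i$ are hermitian and, for some $\beta_i,k_i>0$,
\[
\pm d_i\le\beta_i\varphi,\qquad\|d_i\|_\varphi\le k_i,\qquad\sum_ik_i<\infty,\qquad
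\Gamma:=\sum_i(\beta_ik_i^2)^{1/3}\le1 .
\]
Then, with an absolute constant $C$,
\begin{equation}\label{relbound}
\Big|S(\omega\|\rho)-\tfrac12\|\delta_3+\delta_2\|_\varphi^2\Big|
\le C\Big(\Gamma^3+\|\delta_2\|_\varphi^2+(\|\delta_1\|+\varepsilon)(1+\log\Lambda)+\varepsilon^{1/4}\Big).
\end{equation}
\end{theorem}

\subsection{Proof}

We need two lemmas. They adapt to our purpose known descriptions of the metric and of its relation to relative entropy \cite{Kosaki,LR,GR}.

\subsubsection{Modular representation}

Let $\sigma$ be represented by a cyclic and separating vector $\xi$, with modular objects $\Delta,J$. Put $jx=\Delta^{1/4}x\xi$, so that $j(x^*)=Jjx$, and
\[
w_u(\lambda)=u\lambda^{-1/2}+(1-u)\lambda^{1/2},\qquad W(\nu)=\frac{\pi\nu}{\sinh\pi\nu}\le1 .
\]

\begin{lemma}\label{lemmod}
\begin{enumerate}
\item[(i)] If $g=\bra v|j\,\cdot\,\ket$, then $\|g\|_\sigma^2=\bra v|W(\tfrac1{2\pi}\log\Delta)v\ket$.
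\item[(ii)] For $h\in\cN$, the hermitian part $d$ of $\bra jh|j\,\cdot\,\ket$ satisfies $\pm d\le\|h\|\sigma$.
\item[(iii)] If $\pm d\le\beta\sigma$, then $\|d\|_\sigma^2\le\beta^2\sigma(1)$, and there are $x_u\in\cN$ with
\[
d=Q^u_\sigma(x_u,\cdot),\qquad\|x_u\|\le\frac{\beta}{2\sqrt{u(1-u)}}.
\]
Hence $q^u_\sigma(d)=d(x_u)=Q^u_\sigma(x_u,x_u)$, and $\bra d,g\ket_\sigma=\int_0^1\re g(x_u)\,\dd u$ whenever $\|g\|_\sigma<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the sense of forms, $Q^u_\sigma(x,y)=\bra jx|w_u(\Delta)jy\ket$. As $\cN\xi$ is a core for $\Delta^{1/2}$, we get $q^u_\sigma(g)=\bra v|w_u(\Delta)^{-1}v\ket$. Now $\int_0^1\dd u/w_u(e^{2\pi\nu})=W(\nu)$, which gives (i).

The adjoint of $\bra jh|j\,\cdot\,\ket$ is $\bra jh^*|j\,\cdot\,\ket$. For self-adjoint $h$ we have $\bra jh|jy\ket=\bra\xi|y\,JhJ\,\xi\ket$, with $JhJ$ in the commutant. This gives (ii).

Conversely, by the commutant Radon--Nikodym theorem, any $d$ as in (iii) equals $\bra jh|j\,\cdot\,\ket$ with $\|h\|\le\beta$. The bound on $\|d\|_\sigma$ follows from (i). With $e^{2\pi b}=u/(1-u)$,
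\begin{equation}\label{wcosh}
w_u(e^{2\pi\nu})=2\sqrt{u(1-u)}\,\cosh\pi(\nu-b).
\end{equation}
Since $1/\cosh\pi\nu=\int e^{2\pi is\nu}\dd s/\cosh\pi s$, the operator
\[
x_u=\frac1{2\sqrt{u(1-u)}}\int\frac{e^{-2\pi isb}}{\cosh\pi s}\,\Delta^{is}h\Delta^{-is}\,\dd s
\]
obeys $jx_u=w_u(\Delta)^{-1}jh$ and the stated bound.
\end{proof}

\subsubsection{The Hessian}

\begin{lemma}\label{lemhess}
Let $\rho$ be faithful and positive. Let $V$ be a finite-dimensional real space of hermitian functionals, each lying between two multiples of $\rho$. Let $\mathcal C$ be the open set of $\sigma\in\rho+V$ that dominate a positive multiple of $\rho$. Then $F(\sigma)=S(\sigma\|\rho)+\rho(1)-\sigma(1)$ is $C^2$ on $\mathcal C$, with $F(\rho)=0$, $F'(\rho)=0$ and
\[
F''(\sigma)[e,e']=\bra e,e'\ket_\sigma .
\]
\end{lemma}

\begin{proof}
Let $\sigma,\sigma'\in\mathcal C$. Let $\xi'$ represent $\sigma'$, and let $A$ be the relative modular operator, so that $\|A^{1/2}x\xi'\|^2=\sigma(xx^*)$ and $S(\sigma'\|\sigma)=-\bra\xi'|\log A\,\xi'\ket$. Completing the square gives
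\[
\sup_x\big[2\re(\sigma'-\sigma)(x)-u\sigma'(x^*x)-(1-u)\sigma(xx^*)\big]
=\Big\bra\xi'\Big|\frac{(1-A)^2}{u+(1-u)A}\,\xi'\Big\ket .
\]
Multiply by $1-u$ and integrate over $u$. The function of $A$ becomes $A-1-\log A$, so the result is $S(\sigma'\|\sigma)+\sigma(1)-\sigma'(1)$. In particular $F\ge0=F(\rho)$.

For $\sigma'=\sigma+he$ with $h$ small, the quadratic form under the supremum lies within a factor $1+O(h)$ of $Q^u_\sigma$. Since $q^u_\sigma(e)=q^{1-u}_\sigma(e)$, the integral is $\frac12h^2\|e\|_\sigma^2(1+O(h))$. By \eqref{donald},
\[
F(\sigma+he)+F(\sigma-he)-2F(\sigma)=h^2\|e\|_\sigma^2\,(1+O(h)).
\]
Now $F$ is convex and finite, hence continuous, and $\|e\|_\sigma^2$ is continuous in $\sigma$ by \eqref{compare}. By Schwarz's theorem on symmetric second derivatives, $\partial_e^2F=\|e\|_\sigma^2$ along every line. By polarisation the distributional Hessian is the continuous form $\bra\cdot,\cdot\ket_\sigma$, so $F$ is $C^2$. Finally $F'(\rho)=0$ because $\rho$ is a minimum.
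\end{proof}

\subsubsection{Proof of theorem \ref{threl}}

The hypotheses give $\varphi\le2\rho$, $\|\varphi-\rho\|\le2\varepsilon$ and $\|\cdot\|_\rho^2\le2\|\cdot\|_\varphi^2$.

\emph{Step 1: ordering the pieces.} Put $\gamma_i=(\beta_ik_i^2)^{1/3}$ and $y_i=(\beta_i/k_i)^{1/3}$, so that $\beta_i=\gamma_iy_i^2$ and $k_i=\gamma_i/y_i$. Let $y=(4\Gamma)^{-1/2}$. The indices with $y_i>y$ have $\sum k_i\le2\Gamma^{3/2}$. Among the others, retain finitely many, so that those not retained have $\sum k_i\le\Gamma^{3/2}$. Label the retained ones $1,\ldots,n$ in order of increasing $y_i$.

Write $\bar d_i=d_1+\cdots+d_i$, $\bar d=\bar d_n$, $\sigma=\rho+\bar d$, and
\[
e=\omega-\sigma=g+g',\qquad g=\delta_3+\delta_2-\bar d,\qquad g'=\delta_1+\varphi-\rho .
\]
Then
\begin{equation}\label{gbounds}
\|g\|_\varphi\le\|\delta_2\|_\varphi+3\Gamma^{3/2},\qquad\|g'\|\le\|\delta_1\|+2\varepsilon .
\end{equation}
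The numbers $b_i=2(\beta_1+\cdots+\beta_i)$ satisfy $b_i\le2\Gamma y_i^2\le1/2$. By the ordering,
\begin{equation}\label{sums}
\sum_{i\le l}b_ik_ik_l\le2\Gamma\sum_{i\le l}\gamma_i\gamma_l\frac{y_i}{y_l}\le2\Gamma^3,\qquad
\sum_ib_ik_i\le2\Gamma^2y=\Gamma^{3/2}.
\end{equation}

Apply lemma \ref{lemhess} to the span of $d_1,\ldots,d_n,e$. Convexity and lower semicontinuity make $F$ continuous on the closed segment from $\sigma$ to $\omega$. Taylor's formula gives
\begin{equation}\label{taylor}
S(\omega\|\rho)=F(\sigma)+F'(\sigma)[e]+\int_0^1(1-t)\,\|e\|^2_{\sigma+te}\,\dd t .
\end{equation}

\emph{Step 2: the first two terms.} We go from $\rho$ to $\sigma$ along the segments $\sigma_{i,s}=\rho+\bar d_{i-1}+sd_i$, $0\le s\le1$, on which $\pm(\sigma_{i,s}-\rho)\le b_i\rho$. This gives
\begin{align*}
F(\sigma)&=\sum_{i<l}\int_0^1\bra d_i,d_l\ket_{\sigma_{i,s}}\dd s+\sum_i\int_0^1(1-s)\|d_i\|^2_{\sigma_{i,s}}\dd s,\\
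F'(\sigma)[e]&=\sum_i\int_0^1\bra d_i,g+g'\ket_{\sigma_{i,s}}\dd s .
\end{align*}
In all terms not involving $g'$, we replace $\sigma_{i,s}$ by $\rho$ using \eqref{compare} and \eqref{sums}. For the others, $\pm d_i\le4\beta_i\sigma_{i,s}$, so lemma \ref{lemmod}(iii) gives $|\bra d_i,g'\ket_{\sigma_{i,s}}|\le2\pi\beta_i\|g'\|$. Therefore
\begin{equation}\label{step2}
F(\sigma)+F'(\sigma)[e]=\bra\bar d,\tfrac12\bar d+g\ket_\rho+O\big(\Gamma^3+\Gamma^{3/2}\|g\|_\varphi+\|g'\|\big).
\end{equation}

\emph{Step 3: the integral.} Let $\sigma_t=(1-t)\sigma+t\omega$. Since $\sigma\ge\rho/2\ge\varphi/4$ and $\omega\le2\Lambda\sigma$,
\[
\sigma_t\ge\frac{1-t}4\,\varphi,\qquad\pm e\le\frac{\min(1/t,2\Lambda)}{1-t}\,\sigma_t .
\]
Let $x_u$ represent $e$ with respect to $\sigma_t$, as in lemma \ref{lemmod}(iii), and write $q=q^u_{\sigma_t}$. Then
\[
q(e)=e(x_u)\le q(g)^{1/2}q(e)^{1/2}+\|g'\|\,\|x_u\|,
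\]
so $q(e)\le q(g)+2\|g'\|\,\|x_u\|$. Integrating over $u$ and $t$,
\begin{equation}\label{step3}
0\le\int_0^1(1-t)\|e\|^2_{\sigma_t}\dd t\le4\|g\|_\varphi^2+\pi\|g'\|\,(1+\log2\Lambda).
\end{equation}

\emph{Step 4: from $\rho$ to $\varphi$.} We have $\pm\bar d\le\varphi/4\le\rho/2$. Let $x_u,x_u'$ represent $\bar d$ with respect to $\rho,\varphi$, and put $z_u=x_u-x'_u$. Then $Q^u_\varphi(z_u,\cdot)=Q^u_\varphi(x_u,\cdot)-Q^u_\rho(x_u,\cdot)$, whence
\[
Q^u_\varphi(z_u,z_u)\le\frac{C\varepsilon}{u(1-u)} .
\]
Also $Q^u_\varphi(z_u,z_u)\le4\bar d(x_u)+2\bar d(x_u')\le C(u(1-u))^{-1/2}$. The geometric mean of these two bounds is integrable, so $\int_0^1Q^u_\varphi(z_u,z_u)\dd u\le C\varepsilon^{1/2}$. As $\|\frac12\bar d+g\|_\varphi\le C$, the Cauchy--Schwarz inequality yields
\[
\bra\bar d,\tfrac12\bar d+g\ket_\rho=\bra\bar d,\tfrac12\bar d+g\ket_\varphi+O(\varepsilon^{1/4})
=\tfrac12\|\delta_3+\delta_2\|_\varphi^2-\tfrac12\|g\|_\varphi^2+O(\varepsilon^{1/4}).
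\]
Together with \eqref{gbounds} and \eqref{taylor}--\eqref{step3}, this proves \eqref{relbound}. \qed

\section{Saturation of entanglement in massive quantum field theory}\label{secqft}

\subsection{Main statement}

The theory is specified by the von Neumann algebra $\cM$ of the right half-line, or equivalently of the wedge $x^1>|x^0|$, acting on a Hilbert space $\cH$. The left half-line has the commutant $\cM'$ as its algebra. Translations act by $U(x)=e^{i(x^0H-x^1P)}$, with $H\ge|P|$, and $U(x)\cM U(x)^*\subset\cM$ for $x^1\ge|x^0|$. The vacuum $\Omega$ is translation invariant, and is cyclic and separating for $\cM$. These data form a Borchers triple.

Let $\Delta,J$ be the modular objects of $(\cM,\Omega)$. Borchers' theorem \cite{Borchers} states that
\begin{equation}\label{borchers}
\Delta^{it}(H\pm P)\Delta^{-it}=e^{\pm2\pi t}(H\pm P),\qquad JHJ=H,\qquad JPJ=P .
\end{equation}
Thus $\Delta=e^{2\pi\hat\nu}$, where $\hat\nu$ generates boosts, and both $\Delta$ and $J$ commute with the mass operator $(H^2-P^2)^{1/2}$. By the Stone--von Neumann theorem, an eigenspace of mass $\mu>0$ is a direct sum of copies of $L^2(\R,\dd\theta)$, on which
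\[
H=\mu\cosh\theta,\qquad P=\mu\sinh\theta,\qquad\hat\nu=-i\,\partial_\theta .
\]
Each copy is a \emph{particle species}. We label species by $a$, with masses $m_a$ and projections $P_a$. Only particles in $\cH$ are counted, and not kinks connecting different vacua.

Write $U_\ell=U(0,\ell)$. We make two assumptions.
\begin{enumerate}
\item[(A)] \emph{Mass spectrum.} On $\Omega^\perp$ the spectrum of the mass operator has a minimum $m>0$. Below $2m$ it consists of isolated eigenvalues, each with finitely many species.
\item[(B)] \emph{Modular nuclearity} \cite{BDL,BL}. For some $\ell_0>0$ the map $\cM\ni b\mapsto\Delta^{1/4}U_{\ell_0}b\Omega$ is nuclear. That is, it equals $\sum_kf_k(b)\xi_k$ for bounded functionals $f_k$ and vectors $\xi_k$ with $\sum_k\|f_k\|\|\xi_k\|<\infty$.
\end{enumerate}
Nothing is assumed about scattering, particle production or asymptotic completeness.

On $\cN=\cM'\,\bar\otimes\,\cM$, let $\varphi=\varphi_L\otimes\varphi_R$ be the state given by $\Omega\otimes\Omega$. The vacuum restricted to two half-lines at distance $\ell$ is
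\[
\omega_\ell(a'\otimes b)=\bra\Omega|a'\,U_\ell bU_\ell^*\,\Omega\ket .
\]
We recall below why this extends to a normal state of $\cN$ for $\ell\ge2\ell_0$. Its marginals are $\varphi_L$ and $\varphi_R$, and the mutual information is $I(\ell)=S(\omega_\ell\|\varphi)$.

\begin{theorem}\label{thmain}
Assume (A) and (B). For every $\kappa<3\sqrt3/2$, as $\ell\to\infty$,
\[
I(\ell)=\frac18\sum_{a:\;m_a<3m/2}K_0(2m_a\ell)+O(e^{-\kappa m\ell}).
\]
\end{theorem}

In particular, $I(\ell)$ determines all masses below $(3\sqrt3/4)m$, together with their multiplicities.

Assumption (B) holds for the free boson \cite{BL}. It also holds, for large $\ell_0$, in the integrable models built from a scalar factorising S-matrix that has $S(0)=-1$ and extends to a bounded analytic function on a strip $-\epsilon<\im\theta<\pi+\epsilon$ \cite{Lechner,AL}. These models have a single particle species, and the rest of their spectrum on $\Omega^\perp$ starts at $2m$. For them the result is unconditional.

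\begin{corol}
In all these models, which include the Ising and sinh-Gordon theories, $I(\ell)=\frac18K_0(2m\ell)+O(e^{-\kappa m\ell})$ for every $\kappa<3\sqrt3/2$.
\end{corol}

The next result, proved in appendix \ref{appfree}, limits any improvement of the remainder.

\begin{theorem}\label{thfree}
For the free real scalar field of mass $m$ there is $c>0$ such that, for all large $\ell$,
\[
I(\ell)\ge\frac18K_0(2m\ell)+c\,(m\ell)^{-2}e^{-2\sqrt2\,m\ell}.
\]
Hence the remainder $O(e^{-3m\ell})$ in \eqref{conj} is false.
\end{theorem}

\subsection{Proof}

We choose units with $m=1$ and fix $M=1.98$. There are finitely many species with $m_a<M$, and we call a species \emph{light} if $m_a<1.3$. Let $P_\infty$ be the projection onto masses at least $M$. Constants $C$ do not depend on $\ell$.

We will apply theorem \ref{threl} to $\omega_\ell$. The exchange of light particles gives $\delta_3$, and everything else is divided between $\delta_2$ and $\delta_1$.

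\subsubsection{The vacuum as an operator}

Write $jb=\Delta^{1/4}b\Omega$ for $b\in\cM$. These vectors are dense in $\cH$. We use the known identity (compare \cite{BDL2})
\begin{equation}\label{transfer}
j(U_\ell bU_\ell^*)=e^{-\ell H}jb,\qquad\ell\ge0 .
\end{equation}
Indeed, for real $z$, \eqref{borchers} gives
\[
\Delta^{-iz}U_\ell b\Omega=\exp\big[i\ell(H\sinh2\pi z-P\cosh2\pi z)\big]\Delta^{-iz}b\Omega .
\]
The exponential is a contraction for $0\le\im z\le1/2$. Both sides are continuous on this strip and analytic inside it, and $z=i/4$ gives \eqref{transfer}.

Identify $\cH\otimes\cH$ with the Hilbert--Schmidt operators on $\cH$ by $\xi\otimes\xi'\mapsto|\xi'\ket\bra J\xi|$, and denote their norm by $\|\cdot\|_2$. The modular operator of $(\cN,\varphi)$ is $\Delta^{-1}\otimes\Delta$. Its modular group therefore acts as $X\mapsto\Delta^{it}X\Delta^{it}$, and the map of lemma \ref{lemmod} becomes
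\[
\bj(JaJ\otimes b)=|jb\ket\bra ja|,\qquad a,b\in\cM .
\]
For a bounded operator $X$ on $\cH$, define a functional on the algebraic tensor product by
\[
[X](JaJ\otimes b)=\bra Xja|jb\ket .
\]
It satisfies $[X]^*=[JXJ]$. Since $(JaJ)^*\Omega=\Delta^{1/2}a\Omega$, equation \eqref{transfer} shows that
\begin{equation}\label{split}
\omega_\ell=[e^{-\ell H}]=\varphi+\sum_{m_a<M}[e^{-\ell H}P_a]+[e^{-\ell H}P_\infty].
\end{equation}

If $X$ is Hilbert--Schmidt, then $[X]=\bra X|\bj\,\cdot\,\ket$ is normal. Let $\nu,\nu'$ denote left and right multiplication by $\hat\nu$. Lemma \ref{lemmod}(i) gives
\begin{equation}\label{HS}
\|[X]\|_\varphi^2=\bra X|W(\nu+\nu')X\ket\le\|X\|_2^2 .
\end{equation}

\subsubsection{Consequences of nuclearity}

Put $E=e^{-\ell_0H}$. The use of a nuclear expansion to dominate the vacuum follows \cite{HS}.

\begin{lemma}\label{lemnuc}
There are normal positive functionals $\chi_L$ on $\cM'$ and $\chi_R$ on $\cM$, and a positive operator $R$ on $\cH$, with $\chi_L(1)=\chi_R(1)=\operatorname{Tr}R=z<\infty$, such that the following holds. For every bounded $Y$, the functional $[EYE]$ is normal, and
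\[
\big|[EYE](x)\big|\le\|Y\|\,(\chi_L\otimes\chi_R)(x)\quad(x\ge0),\qquad
\|[EYE]\|\le z\,\|R^{1/2}YR^{1/2}\|_2 .
\]
\end{lemma}

\begin{proof}
By \eqref{transfer}, the map in (B) is $b\mapsto Ejb$. It is normal, so we may replace each $f_k$ by its normal part. Splitting these into positive functionals and absorbing phases, we obtain
\[
Ejb=\sum_k\lambda_kf_k(b)\xi_k
\]
with normal states $f_k$, unit vectors $\xi_k$, and $\lambda_k>0$ of finite sum $z$. Put $f_k'(JaJ)=\overline{f_k(a)}$. Then
\[
[EYE]=\sum_{k,l}\lambda_k\lambda_l\,\bra Y\xi_k|\xi_l\ket\,f'_k\otimes f_l .
\]
Take $\chi_L=\sum\lambda_kf_k'$, $\chi_R=\sum\lambda_kf_k$ and $R=\sum\lambda_k|\xi_k\ket\bra\xi_k|$. The first bound is immediate, and the second is the Cauchy--Schwarz inequality.
\end{proof}

For $\ell\ge2\ell_0$, every term in \eqref{split} is therefore normal. The functional $\omega_\ell$ is positive on the algebraic tensor product, so it is a normal state, and $\omega_\ell\le\chi_L\otimes\chi_R$.

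\begin{lemma}\label{lemheavy}
For $\ell\ge2\ell_0$ we have $[e^{-\ell H}P_\infty]=[X_\infty]+\delta_1$, where $X_\infty=P_\infty X_\infty=JX_\infty J$, the functional $\delta_1$ is hermitian, and
\[
\|X_\infty\|_2^2+\|\delta_1\|\le Ce^{-4M\ell/3}.
\]
\end{lemma}

\begin{proof}
Let $Y=e^{-(\ell-2\ell_0)H}P_\infty$, so that $\|Y\|\le Ce^{-M\ell}$. Let $\Pi$ project onto eigenvectors for the $n$ largest eigenvalues of $R$. Then $\|(1-\Pi)R^{1/2}\|\le(z/n)^{1/2}$, and
\[
\|EY\Pi E\|_2^2\le n\|Y\|^2,\qquad\|[EY(1-\Pi)E]\|\le z^2\|Y\|\,n^{-1/2}.
\]
Choose $n=\lceil e^{2M\ell/3}\rceil$ and take hermitian parts of the two functionals.
\end{proof}

\subsubsection{The Bessel function}

On each species we diagonalise $\hat\nu$ by the Fourier transform $\hat\psi(\nu)=(2\pi)^{-1/2}\int e^{-i\nu\theta}\psi(\theta)\dd\theta$. Then $e^{-\ell H}P_a$ has kernel $T_a(\nu-\nu')$, where
\[
T_a(\tau)=\frac1{2\pi}\int e^{-i\tau\theta-m_a\ell\cosh\theta}\,\dd\theta .
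\]
Shifting the contour by $\mp i\alpha$ shows that, for fixed $\alpha\in(0,\pi/2)$ and $\ell\ge1$,
\begin{equation}\label{Tbound}
|T_a|+|T_a'|+|T_a''|\le Ce^{-\alpha|\tau|-m_a\ell\cos\alpha}.
\end{equation}
By Plancherel's theorem, $\int|T_a|^2=K_0(2m_a\ell)/\pi$. Also $\int W=\pi/2$. Hence
\begin{equation}\label{bessel}
\iint|T_a(\nu-\nu')|^2\,W(\nu+\nu')\,\dd\nu\,\dd\nu'=\frac14K_0(2m_a\ell).
\end{equation}

The operator $e^{-\ell H}P_a$ is not Hilbert--Schmidt, so we approximate it. Fix a smooth $\zeta\ge0$, supported in $[-1,1]$, with $\sum_{n\in\mathbb Z}\zeta(\nu-n)=1$. Let $X_{ann'}$ be the Hilbert--Schmidt operator on species $a$ with kernel
\[
f_{ann'}(\nu,\nu')=\zeta(\nu-n)\,\zeta(\nu'-n')\,T_a(\nu-\nu').
\]

\begin{lemma}\label{lembessel}
For $\ell\ge2\ell_0$ we have $[e^{-\ell H}P_a]=\sum_{n,n'}[X_{ann'}]$ in $\|\cdot\|_\varphi$. The functionals $[e^{-\ell H}P_a]$ have squared norms $\frac14K_0(2m_a\ell)$, and are orthogonal to each other and to $[X_\infty]$.
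\end{lemma}

\begin{proof}
Let $X$ be $e^{-\ell H}P_a$ minus a finite partial sum. Then $[X]$ is normal, and the kernel of $X$ is bounded by $|T_a(\nu-\nu')|$.

For $x$ in the algebraic tensor product, $[X](x)$ is the integral of the conjugate of this kernel against the kernel of $P_a(\bj x)P_a$. It converges absolutely because $T_a\in L^1$. Thus
\[
|[X](x)|^2\le Q^u_\varphi(x,x)\iint\frac{|X(\nu,\nu')|^2}{w_u(e^{2\pi(\nu+\nu')})}\,\dd\nu\,\dd\nu'.
\]
By Kaplansky's density theorem this extends to all $x\in\cN$. Integrating over $u$ gives $\|[X]\|_\varphi^2\le\iint|X|^2W(\nu+\nu')$, which tends to zero by \eqref{bessel} and dominated convergence.

The other statements now follow from \eqref{HS} and \eqref{bessel}. Indeed, the ranges of the operators involved lie in mutually orthogonal subspaces that are invariant under boosts.
\end{proof}

\subsubsection{Creating one particle with a bounded operator}

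Theorem \ref{threl} calls for bounded elements of $\cM$ that create nearly pure one-particle states. We obtain them by moving fixed operators a distance $D$ into the wedge. By \eqref{transfer}, this suppresses heavy states by $e^{-MD}$. We then filter in boost frequency, using the following saddle-point formula.

\begin{lemma}\label{lemsaddle}
Let $\psi$ be analytic for $|\im\theta|<\pi/2$ and bounded in every narrower strip, and let $\alpha_0<\pi/2$. As $x\to\infty$, uniformly for $|\alpha|\le\alpha_0$ and $|\nu-x\sin\alpha|\le3$,
\[
\frac1{\sqrt{2\pi}}\int e^{-i\nu\theta-x\cosh\theta}\psi(\theta)\,\dd\theta
=\frac{e^{-\nu\alpha-x\cos\alpha}}{\sqrt{x\cos\alpha}}\Big(\psi(-i\alpha)+O(x^{-1/2})\Big).
\]
At fixed $x$ and $\alpha$, the $\nu$-derivative of the error term is also $O(x^{-1/2})$.
\end{lemma}

\begin{proof}
After the shift $\theta\to\theta-i\alpha$, the exponent is
\[
-\nu\alpha-x\cos\alpha\cosh\theta+ix\sin\alpha\,(\sinh\theta-\theta)-i(\nu-x\sin\alpha)\theta .
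\]
Drop the last two terms and replace $\psi(\theta-i\alpha)$ by $\psi(-i\alpha)$. Apart from the factor $e^{-\nu\alpha-x\cos\alpha}$, the error is at most
\[
C\int e^{-x\cos\alpha(\cosh\theta-1)}\big(|\theta|+x|\sinh\theta-\theta|\big)\dd\theta=O(1/x),
\]
and the same bound controls its $\nu$-derivative. What remains is a standard Laplace integral.
\end{proof}

Fix a smooth function $\tilde\zeta$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $\xi_{an}$ be the vector of species $a$ with $\hat\xi_{an}(\nu)=\tilde\zeta(\nu-n)$. For $0<\eta\le0.01$ and light $a$, put
\[
\lambda_a=(m_a+\eta)(1+\eta)+\frac\pi2-1<1.9 .
\]

\begin{lemma}\label{lemapprox}
For every light $a$, every $n\in\mathbb Z$ and every integer $p\ge0$, there is $b_{anp}\in\cM$ such that
\[
\|b_{anp}\|\le Ce^{\lambda_a|n|+1.31p},\qquad\|jb_{anp}-\xi_{an}\|\le Ce^{-0.67p}.
\]
The constant may depend on $\eta$, but not on $n$ or $p$.
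\end{lemma}

\begin{proof}
Let $c$ run over all $N$ species with $m_c<M$, and let $\psi^b_c(\theta)$ be the component of $jb$ in species $c$. Since $jb$ lies in the domain of $\Delta^{\pm1/4}$, we have $e^{\pm\pi\nu/2}\hat\psi^b_c\in L^2$. So $\psi^b_c$ satisfies the hypothesis of lemma \ref{lemsaddle}.

\emph{Choice of operators.} For $|y|\le(1+\eta)^{-1}$, put $\alpha_c(y)=\arcsin(y/m_c)$. We claim that
\[
b\mapsto\big(\psi_c^b(-i\alpha_c(y))\big)_c
\]
maps $\cM$ onto $\mathbb C^N$. Otherwise there is $v\neq0$ with $\sum_c\bar v_c\psi^b_c(-i\alpha_c)=0$ for all $b$. Applying this to $\Delta^{is}b\Delta^{-is}$ for all $s$ and taking Fourier transforms, we find $\sum_c\bar v_ce^{\nu\alpha_c}\hat\psi^b_c(\nu)=0$. Then $j\cM$ is orthogonal to the nonzero vector with components $v_ce^{\nu\alpha_c}1_{[0,1]}(\nu)$, which contradicts its density.

By continuity and compactness in $y$, there are finitely many $b_i\in\cM$ such that the matrix $\big(\psi^{b_i}_c(-i\alpha_c(y))\big)_{ci}$ has rank $N$ for all these $y$. Its $N$th singular value is bounded below uniformly. Subtracting constants, we may assume $jb_i\perp\Omega$.

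\emph{Translation.} Let $D=(1+\eta)|n|+p+D_0$, with $D_0$ a large constant, and let $\alpha_c=\alpha_c(n/D)$. By \eqref{transfer} and lemma \ref{lemsaddle}, for $|\nu-n|\le2$ the species-$c$ component of $j(U_Db_iU_D^*)$ is
\[
G_{ci}(\nu)=\frac{e^{-\nu\alpha_c-m_cD\cos\alpha_c}}{\sqrt{m_cD\cos\alpha_c}}\,A_{ci}(\nu),\qquad
A_{ci}(\nu)=\psi^{b_i}_c(-i\alpha_c)+O(D^{-1/2}).
\]
If $D_0$ is large enough, the right inverse $A^*(AA^*)^{-1}$ and its $\nu$-derivative are uniformly bounded. Hence there are smooth functions $v_i(\nu)$ with $\sum_iG_{ci}v_i=\delta_{ca}$ on this interval, and
\[
|v_i|+|v_i'|\le C\sqrt D\,e^{n\alpha_a+m_aD\cos\alpha_a}.
\]
The exponent equals $m_aD+|n|\big(|\alpha_a|-\tan(|\alpha_a|/2)\big)$, which is at most $m_aD+(\frac\pi2-1)|n|$. Using $\sqrt D\le Ce^{\eta D}$, we obtain
\begin{equation}\label{vbound}
|v_i|+|v_i'|\le Ce^{\lambda_a|n|+1.31p}.
\end{equation}

\emph{Filtering.} Write $\tilde\zeta(\nu-n)v_i(\nu)=\int h_i(s)e^{2\pi is\nu}\dd s$. The $L^1$ norm of $h_i$ is bounded by a constant times the Sobolev $H^1$ norm of the left-hand side, and so obeys the bound \eqref{vbound}. Define
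\[
b_{anp}=\sum_i\int h_i(s)\,\Delta^{is}U_Db_iU_D^*\Delta^{-is}\,\dd s .
\]
This operator has the required norm. The part of $jb_{anp}$ with mass below $M$ is exactly $\xi_{an}$. The rest has norm at most
\[
Ce^{\lambda_a|n|+1.31p-MD}\le Ce^{-0.67p},
\]
because $\lambda_a<M$.
\end{proof}

\subsubsection{Proof of theorem \ref{thmain}}

Fix $\kappa<3\sqrt3/2$. In \eqref{split}, set
\[
\delta_3=\sum_{m_a<1.3}[e^{-\ell H}P_a],\qquad
\delta_2=\sum_{1.3\le m_a<M}[e^{-\ell H}P_a]+[X_\infty],
\]
and take $\delta_1$ from lemma \ref{lemheavy}. All three are hermitian, by \eqref{borchers}. Since $4M/3=2.64$, lemmas \ref{lemheavy} and \ref{lembessel} give
\begin{equation}\label{small}
\|\delta_2\|_\varphi^2+\|\delta_1\|\le Ce^{-2.6\ell},\qquad
\tfrac12\|\delta_3+\delta_2\|_\varphi^2=\frac18\sum_{m_a<3/2}K_0(2m_a\ell)+O(e^{-2.6\ell}).
\end{equation}

\emph{Bounded pieces.} Let $c_{an0}=b_{an0}$, and $c_{anp}=b_{anp}-b_{an,p-1}$ for $p\ge1$. By lemma \ref{lemapprox},
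\[
\sum_pjc_{anp}=\xi_{an},\qquad\|c_{anp}\|\le Ce^{\lambda_a|n|+1.31p},\qquad\|jc_{anp}\|\le Ce^{-0.67p}.
\]
For a multi-index $i=(a,n,n',p,p')$ with $a$ light, define
\[
X_i=f_{ann'}(\nu,\nu')\;|jc_{anp}\ket\bra jc_{an'p'}|,
\]
where $\nu,\nu'$ act as in \eqref{HS}. Then $\sum_{p,p'}X_i=X_{ann'}$ in Hilbert--Schmidt norm. Let $d_i$ be the hermitian part of $[X_i]$. By lemma \ref{lembessel}, $\delta_3=\sum_id_i$.

Write $f_{ann'}(\nu,\nu')=\iint\check f(s,s')e^{2\pi i(s\nu-s'\nu')}\dd s\,\dd s'$. Then $X_i=\bj h$, with
\[
h=\iint\check f(s,s')\;J\Delta^{is'}c_{an'p'}\Delta^{-is'}J\otimes\Delta^{is}c_{anp}\Delta^{-is}\,\dd s\,\dd s'\in\cN .
\]
The $L^1$ norm of $\check f$ is bounded by a constant times the Sobolev $H^2$ norm of $f_{ann'}$. By \eqref{Tbound}, this norm and $\sup|f_{ann'}|$ are both at most $CB_i$, where
\[
B_i=e^{-\vartheta_a|n-n'|-m_a\ell\cos\vartheta_a},\qquad\vartheta_a=(\lambda_a+\eta)/3 .
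\]
On the support of $f_{ann'}$ we have $W(\nu+\nu')\le Ce^{-3|n+n'|}$. By lemma \ref{lemmod}(ii) and \eqref{HS}, we may therefore take
\[
\beta_i=CB_i\,e^{\lambda_a(|n|+|n'|)+1.31(p+p')},\qquad
k_i=CB_i\,e^{-\frac32|n+n'|-0.67(p+p')}.
\]
Clearly $\sum_ik_i<\infty$. Since $|n|+|n'|\le|n-n'|+|n+n'|$,
\[
\beta_ik_i^2\le C\exp\big[-3m_a\ell\cos\vartheta_a-\eta|n-n'|-|n+n'|-0.03(p+p')\big].
\]
The cube roots are summable, and $\Gamma^3\le C\max_ae^{-3m_a\ell\cos\vartheta_a}$.

As $\eta\to0$, we have $\vartheta_a\to\pi/6+(m_a-1)/3$. The function $3\mu\cos(\pi/6+(\mu-1)/3)$ is increasing on $[1,1.3]$, and equals $3\sqrt3/2$ at $\mu=1$. So for $\eta$ small enough,
\begin{equation}\label{Gamma}
\Gamma^3\le Ce^{-\kappa\ell}.
\end{equation}

\emph{Reference state.} Let $\varepsilon_0=e^{-12\ell}$, and define $\rho=\rho_L\otimes\rho_R$ by
\[
\rho_{L,R}=\frac{\varphi_{L,R}+\varepsilon_0\chi_{L,R}}{1+\varepsilon_0z}.
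\]
Then $\rho\ge(1-2z\varepsilon_0)\varphi$, and $\omega_\ell\le\chi_L\otimes\chi_R\le(z+1/\varepsilon_0)^2\rho$. For large $\ell$, theorem \ref{threl} thus applies with $\varepsilon=2z\varepsilon_0$ and $\log\Lambda=O(\ell)$. By \eqref{small} and \eqref{Gamma}, and because $2.6>3\sqrt3/2$,
\[
S(\omega_\ell\|\rho)=\frac18\sum_{m_a<3/2}K_0(2m_a\ell)+O(e^{-\kappa\ell}).
\]
Finally, $0\le S(\varphi_{L,R}\|\rho_{L,R})\le z\varepsilon_0$. By \eqref{chain}, $I(\ell)$ differs from $S(\omega_\ell\|\rho)$ by at most $2z\varepsilon_0$. \qed

\section{Conclusion}\label{secconc}

We have shown that the approach of vacuum entanglement to saturation is fixed by the lightest masses, with the predicted coefficient $1/8$, in every massive two-dimensional theory satisfying (A) and (B). The Bessel function is the Hilbert--Schmidt norm of one-particle exchange, weighted by the Kubo--Mori function of the boost frequency. The interaction enters only the error estimates.

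Three questions remain. First, the best general exponent in the remainder lies between $3\sqrt3/2$ and $2\sqrt2$, and we have not determined it. Accordingly, theorem \ref{thmain} does not resolve the terms with $m_a\ge(3\sqrt3/4)m$. Theorem \ref{thfree} shows that the terms with $\sqrt2m<m_a<3m/2$, which \eqref{conj} would resolve, are smaller than a correction that a single free particle already produces.

Second, the proof makes no use of integrability, but the published verifications of (B) known to us concern free and integrable models. For non-integrable theories the result is conditional on this phase-space assumption.

Third, we have treated only the vacuum. Theorem \ref{threl} applies to any pair of states admitting the required decomposition, and it may be useful for other regions, for higher dimensions and for the excited states of \cite{graphs}.

\appendix
\section{The free boson: proof of theorem \ref{thfree}}\label{appfree}

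We set $m=1$, and use $\Delta$, $J$ and $T=e^{-\ell H}$ for the one-particle operators. The argument is an operator form of the Gaussian methods reviewed in \cite{CH}. Related all-order expansions for the Ising model are given in \cite{CDIsing}.

The algebra $\cM$ is generated by the exponentials of the fields $\phi(f)$, where $\phi(f)\Omega=f$ and $f$ belongs to the real subspace $\mathcal K=\{f:J\Delta^{1/2}f=f\}$. The commutator is non-degenerate on $\mathcal K$, since $\Delta$ has no eigenvalue $1$. We can therefore choose increasing finite-dimensional symplectic subspaces $\mathcal K_n\subset\mathcal K$ with dense union. Restrict to the fields $\phi(Jf)$ and $\phi(U_\ell f)$ with $f\in\mathcal K_n$. This gives a Gaussian state of finitely many modes, with mutual information $I_n\le I(\ell)$.

For such a state, let $G$ be the matrix of two-point functions of hermitian fields, and put $G^u=uG+(1-u)G^{\rm T}$. In Williamson normal form, a mode with symplectic eigenvalue $s$ contributes $s^2-(u-\frac12)^2$ to $\det G^u$. Its entropy is
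\[
(s+\tfrac12)\log(s+\tfrac12)-(s-\tfrac12)\log(s-\tfrac12)=1+\frac12\int_0^1\log\big(s^2-(u-\tfrac12)^2\big)\dd u .
\]
So the entropy of the state is $\frac12\int_0^1\log\det G^u\,\dd u$, up to a term that depends only on the commutators and cancels in $I_n$.

Identify a complex combination $f$ of elements of $\mathcal K_n$ with $\Delta^{1/4}f$. The right and left blocks of $G^u$ are then the forms $w_u(\Delta)$ and $w_{1-u}(\Delta)$. By \eqref{transfer}, the mixed block is the form $T$. Therefore
\[
I_n=-\frac12\int_0^1\log\det\big(1-Z_{u,n}^*Z_{u,n}\big)\,\dd u ,
\]
where $Z_{u,n}$ is the compression of
\[
Z_u=w_{1-u}(\Delta)^{-1/2}\,T\,w_u(\Delta)^{-1/2}
\]
to finite-dimensional subspaces. These subspaces increase with $n$ and have dense unions, because $\mathcal K+i\mathcal K$ is the domain of $\Delta^{1/2}$. Using $-\log(1-x)\ge x+x^2/2$ and monotone convergence,
\begin{equation}\label{freelower}
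I(\ell)\ge\frac12\int_0^1\|Z_u\|_2^2\,\dd u+\frac14\int_0^1\|Z_u\|^4\,\dd u .
\end{equation}

Use the variable $b$ of \eqref{wcosh}, for which $\dd u=\frac\pi2\,\dd b/\cosh^2\pi b$. The kernel of $Z_u$ is
\[
Z_u(\nu,\nu')=\frac{\cosh\pi b\;\,T(\nu-\nu')}{\sqrt{\cosh\pi(\nu+b)\,\cosh\pi(\nu'-b)}}.
\]
Since
\[
\frac\pi2\int\frac{\dd b}{\cosh\pi(\nu+b)\,\cosh\pi(\nu'-b)}=W(\nu+\nu'),
\]
equation \eqref{bessel} shows that the first term in \eqref{freelower} is exactly $\frac18K_0(2\ell)$.

For the second term, let $\tau_0=\ell/\sqrt2$. The function $T(\tau)$ is real and even. Lemma \ref{lemsaddle}, with $\psi=1$ and $\alpha=\pi/4$, gives
\[
T(\tau)\ge c\,\ell^{-1/2}e^{-(1+\pi/4)\tau_0}\qquad\text{for }\big||\tau|-\tau_0\big|\le3 .
\]
For $b\in[\tau_0/2,\tau_0/2+1]$, test $Z_u$ between the indicator functions of $[-b,-b+1]$ and $[b,b+1]$. We find
\[
\|Z_u\|\ge c\,e^{\pi b}\ell^{-1/2}e^{-(1+\pi/4)\tau_0}.
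\]
Integrating over this range of $b$,
\[
\int_0^1\|Z_u\|^4\,\dd u\ge c\,e^{\pi\tau_0}\,\ell^{-2}e^{-(4+\pi)\tau_0}=c\,\ell^{-2}e^{-2\sqrt2\,\ell}.\qquad\qed
\]

\begin{thebibliography}{99}
\bibitem{qubit} O.~A. Castro-Alvaredo, C. De Fazio, B. Doyon and I.~M. Sz\'ecs\'enyi, Entanglement content of quasiparticle excitations, Phys. Rev. Lett. {\bf 121}, 170602 (2018).
\bibitem{graphs} O.~A. Castro-Alvaredo, C. De Fazio, B. Doyon and I.~M. Sz\'ecs\'enyi, Entanglement content of quantum particle excitations III. Graph partition functions, arXiv:1904.02615 (2019).
\bibitem{CCD} J.~L. Cardy, O.~A. Castro-Alvaredo and B. Doyon, Form factors of branch-point twist fields in quantum integrable models and entanglement entropy, J. Stat. Phys. {\bf 130}, 129 (2008).
\bibitem{CD} O.~A. Castro-Alvaredo and B. Doyon, Bi-partite entanglement entropy in integrable models with backscattering, J. Phys. A {\bf 41}, 275203 (2008).
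\bibitem{Doyon} B. Doyon, Bi-partite entanglement entropy in massive two-dimensional quantum field theory, Phys. Rev. Lett. {\bf 102}, 031602 (2009).
\bibitem{CH} H. Casini and M. Huerta, Entanglement entropy in free quantum field theory, J. Phys. A {\bf 42}, 504007 (2009).
\bibitem{HS} S. Hollands and K. Sanders, Entanglement Measures and Their Properties in Quantum Field Theory, Springer (2018).
\bibitem{PW} L. Panebianco and B. Wegener, Entanglement entropy in CFT and modular nuclearity, arXiv:2108.09074; Modular nuclearity and entanglement measures, arXiv:2110.05823.
\bibitem{Xu} F. Xu, Some results on relative entropy in quantum field theory, arXiv:1810.10642 (2018).
\bibitem{AF} C. Ag\'on and T. Faulkner, Quantum corrections to holographic mutual information, JHEP {\bf 08}, 118 (2016).
\bibitem{CTT} H. Casini, E. Test\'e and G. Torroba, Mutual information superadditivity and unitarity bounds, JHEP {\bf 09}, 046 (2021).
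\bibitem{OP} M. Ohya and D. Petz, Quantum Entropy and Its Use, Springer (1993).
\bibitem{Kosaki} H. Kosaki, Relative entropy of states: a variational expression, J. Operator Theory {\bf 16}, 335 (1986).
\bibitem{LR} A. Lesniewski and M.~B. Ruskai, Monotone Riemannian metrics and relative entropy on noncommutative probability spaces, J. Math. Phys. {\bf 40}, 5702 (1999).
\bibitem{GR} L. Gao and C. Rouz\'e, Complete entropic inequalities for quantum Markov chains, Arch. Ration. Mech. Anal. {\bf 245}, 183 (2022).
\bibitem{Borchers} H.-J. Borchers, The CPT-theorem in two-dimensional theories of local observables, Commun. Math. Phys. {\bf 143}, 315 (1992).
\bibitem{BDL} D. Buchholz, C. D'Antoni and R. Longo, Nuclear maps and modular structures I, J. Funct. Anal. {\bf 88}, 233 (1990).
\bibitem{BL} D. Buchholz and G. Lechner, Modular nuclearity and localization, Ann. Henri Poincar\'e {\bf 5}, 1065 (2004).
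\bibitem{Lechner} G. Lechner, Construction of quantum field theories with factorizing S-matrices, Commun. Math. Phys. {\bf 277}, 821 (2008).
\bibitem{AL} S. Alazzawi and G. Lechner, Inverse scattering and locality in integrable quantum field theories, arXiv:1608.02359; Commun. Math. Phys. {\bf 354}, 913 (2017).
\bibitem{BDL2} D. Buchholz, C. D'Antoni and R. Longo, Nuclearity and thermal states in conformal field theory, Commun. Math. Phys. {\bf 270}, 267 (2007).
\bibitem{CDIsing} O.~A. Castro-Alvaredo and B. Doyon, Bi-partite entanglement entropy in massive QFT with a boundary: the Ising model, J. Stat. Phys. {\bf 134}, 105 (2009).
\end{thebibliography}

\end{document}
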